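\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\spt}{spt}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title{An Alt--Caffarelli--Friedman inequality for L\'evy operators\\
and the separation of phases in nonlocal free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inequality of Friedland--Hayman type for every translation invariant linear operator that satisfies the maximum principle and annihilates constants. No symmetry, homogeneity or extension problem is needed. It yields an Alt--Caffarelli--Friedman inequality with the sharp rate for nonlocal operators with measurable kernels. We use it to show that the two phases of a minimizer of the nonlocal two-phase Bernoulli problem never touch. The result covers kernels of any order up to and including the borderline order two, gives an explicit lower bound for the gap, and fails once a Laplacian is added to the operator. For kernels of order $2s$ we obtain separation and $C^{0,s}$ regularity for almost minimizers with an arbitrary gauge.
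\end{abstract}
\maketitle

\section{Introduction}

\subsection{Two Phases and the Alt--Caffarelli--Friedman Formula}
Fix $\lambda^\pm>0$ and let $Q=\lambda^+\chi_{(0,\infty)}+\lambda^-\chi_{(-\infty,0)}$. The positive and negative phases of a minimizer of $\int|\nabla u|^2+Q(u)$ may share part of their boundaries. Their contact has been studied since the work of Alt, Caffarelli and Friedman \cite{ACF}; see \cite{DSV,FSV} for recent results. The basic tool is the monotonicity formula of \cite{ACF}, extended in \cite{CJK} to bounded right-hand sides. It implies that if two nonnegative subharmonic functions have disjoint supports, then the product of their averages on $B_r$ is $O(r^2)$. Behind it lies the Friedland--Hayman inequality on the sphere, which is proved by symmetrization \cite{FH} or by optimal transport \cite{BJ}.

The fractional problem, whose one-phase version goes back to \cite{CRS}, behaves differently. Allen and Petrosyan \cite{AP}, for $s=1/2$, and Allen \cite{A}, for $0<s<1$, discovered that the two phases of a minimizer cannot touch. Allen and Smit Vega Garcia \cite{AS} carried this over to almost minimizers by a blow-up argument which ends with an application of \cite{A}. They also point out that the usual derivation of a Weiss formula breaks down for almost minimizers.

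All of these proofs take place in the extension of Caffarelli and Silvestre \cite{CS}. So do the formulas of Alt--Caffarelli--Friedman type of Terracini, Verzini and Zilio \cite{TVZ1,TVZ2}, whose exponent is defined through an optimal partition problem. For general kernels neither an extension nor rotational symmetry is available. Ros-Oton and Weidner \cite{RW1,RW2} developed the one-phase theory in that setting, but we are not aware of a two-phase inequality or a separation theorem there.

Two questions therefore arise. Which operators satisfy an Alt--Caffarelli--Friedman inequality? And which property of the fractional Laplacian keeps the phases apart? We show that translation invariance and the maximum principle suffice for the first. For the second we show that, within a large class of operators, the absence of a second order term suffices.

\subsection{L\'evy Operators}
A \emph{L\'evy operator} on $\R^n$, $n\geq1$, has the form
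\[
Lf(x)=-\operatorname{tr}(aD^2f(x))-b\cdot\nabla f(x)-\int\big(f(x+y)-f(x)-y\cdot\nabla f(x)\chi_{B_1}(y)\big)\,\nu(dy).
\]
Here $a$ is a nonnegative symmetric matrix, $b\in\R^n$, and $\nu$ is a nonnegative measure on $\R^n\setminus\{0\}$ with $\int\min\{1,|y|^2\}\,d\nu<\infty$. By Courr\`ege's theorem \cite{Co}, these are the translation invariant linear operators that satisfy the global maximum principle and annihilate constants. Examples include the Laplacian, the heat operator (on space-time), finite difference Laplacians, and all stable operators, symmetric or not. We denote by $X_t$ the L\'evy process generated by $-L$, and set $P_tf(x)=\mathbb{E}f(x+X_t)$. Inequalities involving $L$ are understood in the sense of distributions.

In the free boundary problem we consider
\[
Lu(x)=\text{p.v.}\int_{\R^n}(u(x)-u(x+y))K(y)\,dy .
\]
Let $j:(0,\infty)\to(0,\infty)$ be nonincreasing, and define
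\[
h(r)=\int_{\R^n}\min\{1,|y|^2/r^2\}\,j(|y|)\,dy,\qquad V(r)=h(r)^{-1/2}.
\]
We assume that $h$ is finite, that $K$ is even and measurable, and that for some $\Lambda\ge1$ and $\beta>0$,
\begin{equation}\label{K}
\Lambda^{-1}j(|y|)\le K(y)\le\Lambda j(|y|),\qquad j(r)\le\Lambda j(2r),\qquad
h(\theta r)\ge\Lambda^{-1}\theta^{-\beta}h(r)
\end{equation}
for all $y\neq0$, $r>0$ and $0<\theta\le1$. If $j(r)=r^{-n-2s}$, we say that $K$ has \emph{order $2s$}; then $V(r)$ is a multiple of $r^s$. Sums of such kernels also satisfy \eqref{K}, as does the kernel of borderline order two
\begin{equation}\label{log}
j(r)=r^{-n-2}\log^{-2}(e+1/r).
\end{equation}
We measure the size of a function at scale $r$ by its mean, tail included:
\[
T(v;x,r)=\int|v(x+y)|\,\pi_r(y)\,dy,\qquad
\pi_r(y)=r^{-n}\chi_{\{|y|<r\}}+\frac{j(|y|)}{h(r)}\chi_{\{|y|\ge r\}}.
\]
We abbreviate $T_r(v)=T(v;0,r)$. All functions to which $L$ is applied have $T_1(v)<\infty$.

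\subsection{Almost Minimizers}
Let
\[
\E(u,\varphi)=\frac12\iint(u(x)-u(y))(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy,\qquad\E(\varphi)=\E(\varphi,\varphi).
\]
For a ball $B$, let $H_0(B)$ be the space of $\varphi\in L^2(\R^n)$ that vanish outside $B$ and have $\E(\varphi)<\infty$. We call $u:\R^n\to\R$ \emph{admissible} in an open set $D$ if $T_1(u)<\infty$ and $\iint_{B\times B}(u(x)-u(y))^2K(x-y)<\infty$ for all balls $B\Subset D$. The energy of interest is $\E(u)+\int Q(u)$. It may be infinite, but its increments are well defined.

\begin{definition}
Let $\omega\ge0$ be nondecreasing with $\omega(0+)=0$. A function $u$, admissible in $D$, is an \emph{almost minimizer} in $D$ with gauge $\omega$ if
\begin{equation}\label{almost}
\E(\varphi)+2\E(u,\varphi)+\int_{B_r(x)}\big(Q(u+\varphi)-Q(u)\big)\ge-\omega(r)r^n
\end{equation}
for all $B_r(x)\Subset D$ and $\varphi\in H_0(B_r(x))$. If $\omega\equiv0$, then $u$ is a \emph{minimizer}.
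\end{definition}

The error in \eqref{almost} is additive, as in condition (H2) of \cite{AS}. We write $u^\pm=\max\{\pm u,0\}$, and $\spt$ denotes the essential support. Constants are \emph{universal} if they depend only on $n,\Lambda,\beta$ and $\lambda^\pm$; in particular, they do not depend on $j$.

\subsection{Main Results}
The first result bounds a subsolution in terms of the density of its zero set.

\begin{theorem*}[Friedland--Hayman inequality, see Theorem \ref{t:FH}]
Let $L$ be any L\'evy operator and $q>0$. If $w\ge0$ is bounded and $Lw+qw\le q$ in $\R^n$, then for every $t>0$,
\[
P_tw\le\exp\Big(-\sum_{k=1}^\infty\frac{e^{-qkt}}{k}\,P_{kt}\chi_{\{w=0\}}\Big)\qquad\text{a.e.}
\]
If $w_1,w_2$ are two such functions and $w_1w_2=0$, then $P_tw_1\cdot P_tw_2\le qt$ a.e.
\end{theorem*}

The proof is short and combinatorial, and it is independent of the dimension. For the operators in \eqref{K} the inequality can be localized.

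\begin{theorem*}[Alt--Caffarelli--Friedman inequality, see Theorem \ref{t:ACF}]
Assume \eqref{K}. Let $v_1,v_2\ge0$ satisfy $v_1v_2=0$ in $\R^n$ and $Lv_i\le0$ in $B_R$. Then $\Phi(r)=h(r)T_r(v_1)T_r(v_2)$ satisfies $\Phi(r)\le C\Phi(R)$ for all $0<r\le R$, with $C$ universal.
\end{theorem*}

Our main application is the following.

\begin{theorem*}[Separation of free boundaries, see Theorem \ref{t:sep}]
Assume \eqref{K}, and let $u$ be a minimizer in $B_2$ with $T_2(u)\le AV(1)$. If $x_\pm\in B_1\cap\spt u^\pm$, then $d=|x_+-x_-|$ is positive and
\[
d^2h(d)\ge c\,h(1),\qquad c=c(n,\Lambda,\beta,\lambda^\pm,A)>0 .
\]
\end{theorem*}

For $K=(1-s)|y|^{-n-2s}$ with $1/2\le s<1$, this gives $d\ge e^{-C/(1-s)}$ with $C$ independent of $s$. For the kernel \eqref{log}, the rescaled operators converge to the Laplacian, whose phases can touch. Separation is then invisible in the blow-up limit, and it is essential that our inequality loses nothing in the rate. If a Laplacian is actually present, the conclusion is false (Proposition \ref{p:touch}).

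\begin{theorem*}[Almost minimizers, see Theorems \ref{t:reg} and \ref{t:sep2}]
Let $K$ have order $2s$, and let $u$ be an almost minimizer in $B_2$ with any gauge. Then $u\in C^{0,s}(B_{3/2})$, and the sets $\{u>0\}\cap B_1$ and $\{u<0\}\cap B_1$ are at a positive distance from each other.
\end{theorem*}

We give two further applications to kernels of order $2s$. Corollary \ref{c:bdry} is a $C^{0,s}$ boundary estimate under a purely measure theoretic condition on the domain. Theorem \ref{t:seg} gives $C^{0,s}$ regularity for segregated minimizers, a problem studied for the fractional Laplacian in \cite{TZ}.

\subsection{Outline of the Paper}
Section \ref{S:FH} contains the inequality for L\'evy operators, and Section \ref{S:sub} its local version. Optimal regularity is treated in Section \ref{S:reg}, and nondegeneracy in Section \ref{S:nondeg}. In Section \ref{S:sep} we combine these results to separate the phases.

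\section{A Friedland--Hayman inequality for L\'evy operators}\label{S:FH}

We begin with a statement about random walks. When $A$ is a half-space, \eqref{spitzer} below is an equality, due to Sparre Andersen \cite{SA} and Spitzer \cite{Sp}; see also \cite[Chapter XII]{Fe}. The use of cyclic shifts is borrowed from the classical proofs of that identity. The point here is that one inequality survives for an arbitrary set.

\begin{lemma}\label{l:walk}
Let $Y_1,Y_2,\dots$ be independent and identically distributed in $\R^n$, let $S_k=Y_1+\dots+Y_k$, and let $A$ be a Borel set. Put $p_0=1$ and $p_N=\PP(S_1,\dots,S_N\in A)$. Then
\begin{equation}\label{spitzer}
Np_N\le\sum_{k=1}^N\PP(S_k\in A)\,p_{N-k}\qquad\text{for all }N\ge1 .
\end{equation}
Consequently,
\begin{equation}\label{gen}
\sum_{N\ge0}p_Nz^N\le\exp\Big(\sum_{k\ge1}\frac{z^k}{k}\PP(S_k\in A)\Big)\qquad\text{for }0\le z<1 .
\end{equation}
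\end{lemma}

\begin{proof}
Call a finite sequence of vectors \emph{good} if all of its nonempty partial sums lie in $A$. An initial segment of a good sequence is good. For $0\le a<k$, say that a sequence of length $k$ has \emph{type $a$} if it is good, but none of the sequences obtained by deleting its first $1,2,\dots,a$ terms is good. Let $\tau(k,a)$ be the probability that $(Y_1,\dots,Y_k)$ has type $a$.

Fix $1\le m\le N$. If $(Y_1,\dots,Y_N)$ is good, let $i$ be the largest index in $\{1,\dots,m\}$ such that $(Y_i,\dots,Y_N)$ is good. Then $(Y_1,\dots,Y_{i-1})$ is good and $(Y_i,\dots,Y_N)$ has type $m-i$. By independence,
\[
p_N\le\sum_{i=1}^mp_{i-1}\,\tau(N-i+1,m-i).
\]
Summing over $m$ gives
\[
Np_N\le\sum_{k=1}^Np_{N-k}\sum_{a=0}^{k-1}\tau(k,a).
\]

It remains to show that the inner sum is at most $\PP(S_k\in A)$. For $0\le a<k$, consider the cyclic shift
\[
R_a=(Y_{k-a},\dots,Y_k,Y_1,\dots,Y_{k-a-1}),
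\]
and let $E_a$ be the event that $R_a$ has type $a$. Then $\PP(E_a)=\tau(k,a)$. Also $E_a\subset\{S_k\in A\}$, because the terms of $R_a$ add up to $S_k$. If $b<a$, then deleting the first $a-b$ terms of $R_a$ leaves an initial segment of $R_b$. That segment is good on $E_b$ and is not good on $E_a$. Hence the events $E_a$ are disjoint, and \eqref{spitzer} follows.

If $G(z)$ denotes the left side of \eqref{gen}, then \eqref{spitzer} gives $zG'(z)\le G(z)\sum_kz^k\PP(S_k\in A)$. Since $G(0)=1$, integration yields \eqref{gen}.
\end{proof}

\begin{theorem}\label{t:FH}
Let $L$ be a L\'evy operator and $q>0$. If $w\in L^\infty(\R^n)$ is nonnegative and $Lw+qw\le q$ in $\R^n$, then for every $t>0$,
\begin{equation}\label{FH}
P_tw\le\exp\Big(-\sum_{k=1}^\infty\frac{e^{-qkt}}{k}\,P_{kt}\chi_{\{w=0\}}\Big)\qquad\text{a.e.}
\end{equation}
If $w_1,\dots,w_m$ are such functions and $w_iw_l=0$ for $i\ne l$, then
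\begin{equation}\label{product}
P_tw_1\cdots P_tw_m\le(qt)^{m-1}\qquad\text{a.e.}
\end{equation}
\end{theorem}

\begin{proof}
Fix a Borel representative of $w$. Its mollifications $w_\epsilon$ have bounded derivatives and satisfy $Lw_\epsilon+qw_\epsilon\le q$ pointwise. Hence $\frac{d}{dt}(e^{-qt}P_tw_\epsilon)\ge-qe^{-qt}$. We integrate and let $\epsilon\to0$, using that $P_t$ commutes with mollification. With $z=e^{-qt}$ this gives
\begin{equation}\label{mean}
w\le zP_tw+1-z\qquad\text{a.e.}
\end{equation}
In particular $w\le1$ a.e.

Consider the random walk $S_k=X_{kt}$. By Fubini's theorem, for a.e.\ $x$ the points $x+S_k$ almost surely avoid the null set on which \eqref{mean} or $w\le 1$ fails. Fix such an $x$, let $A=\{w>0\}-x$, and set
\[
a_k=\mathbb{E}\big[w(x+S_k);\ S_1,\dots,S_k\in A\big].
\]
Since $w(x+\cdot)$ vanishes outside $A$, we have $a_1=P_tw(x)$, and \eqref{mean} gives $a_k\le za_{k+1}+(1-z)p_k$. Iterating, we find $za_1\le(1-z)\sum_{k\ge1}z^kp_k$. As $a_1\le1$, we conclude from \eqref{gen} that
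\[
a_1\le1-z+za_1\le(1-z)\sum_{k\ge0}z^kp_k\le\exp\Big(-\sum_{k\ge1}\frac{z^k}{k}\PP(S_k\notin A)\Big).
\]
In the last step we used $1-z=\exp(-\sum_kz^k/k)$. This proves \eqref{FH}.

For \eqref{product}, note that $\sum_i\chi_{\{w_i=0\}}\ge m-1$. Multiplying the inequalities \eqref{FH} therefore bounds the product by $(1-z)^{m-1}\le(qt)^{m-1}$.
\end{proof}

If $X_t$ has a density, then both sides of \eqref{FH} and \eqref{product} are continuous, so these inequalities hold at every point. The argument for \eqref{mean} also shows that a bounded $w$ with $Lw\le M$ satisfies
\begin{equation}\label{dynkin}
w\le P_tw+Mt\qquad\text{a.e.}
\end{equation}

\begin{remark}
Let $L=-\Delta$, and consider a cone occupying a fraction $\sigma$ of the sphere. Apply \eqref{FH} to a truncation of its positive homogeneous harmonic function. This shows that the degree of homogeneity is at least $2(1-\sigma)$, and so recovers the Friedland--Hayman inequality \cite{FH}: the degrees of two disjoint cones add up to at least $2$. Half-spaces show that the exponent in \eqref{product} is sharp for $m=2$.
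\end{remark}

Our first application needs no barrier. For boundary estimates in $C^{1,\alpha}$ and Dini domains, see \cite{RW1,G}.

\begin{corollary}\label{c:bdry}
Let $K$ have order $2s$. Let $w\ge0$ be bounded with $Lw+w\le1$ in $\R^n$, and suppose that
\[
I=\int_{\{w>0\}\cap\{y_n<0\}}\min\{|y|^{-n},|y|^{-n-2s}\}\,dy<\infty .
\]
Then $w(x)\le Ce^{CI}|x|^s$ for a.e.\ $x\in B_1$, where $C=C(n,s,\Lambda)$.
\end{corollary}

\begin{proof}
By \cite{CK}, the density of $X_t$ is comparable to $\min\{t^{-n/2s},t|y|^{-n-2s}\}$. Denoting it by $k_t$, we deduce that
\[
\sum_{l\geq 1}\frac{e^{-lt}}{l}k_{lt}(y)\le C\min\{|y|^{-n},|y|^{-n-2s}\}.
\]
By symmetry, $X_{lt}$ lies in $\{y_n<0\}$ with probability $1/2$. Hence \eqref{FH} gives $P_tw(0)\le e^{CI}t^{1/2}$. For a.e.\ $|x|\le t^{1/2s}$, \eqref{dynkin} and the same heat kernel bounds give $w(x)\le CP_tw(0)+t$. The result follows.
\end{proof}

\section{Subsolutions}\label{S:sub}

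From now on we assume \eqref{K}. The function $h$ is nonincreasing, and $r^2h(r)$ is nondecreasing. Together with \eqref{K} and the monotonicity of $j$, this gives, for $0<\theta\le1$,
\begin{equation}\label{basic}
\theta V(r)\le V(\theta r)\le C\theta^{\beta/2}V(r),\qquad r^nj(r)\le Ch(r),\qquad\pi_r\le Cr^{-n},\qquad\int\pi_r\le C .
\end{equation}
If $B_\rho(x)\subset B_r$ and $|y|\ge r$, then $|y-x|\ge(\rho/r)|y|$. It follows that, with $\gamma=n+\log_2\Lambda$,
\begin{equation}\label{compare}
T(v;x,\rho)\le C(r/\rho)^\gamma\,T(v;x_0,r)\qquad\text{whenever }B_\rho(x)\subset B_r(x_0).
\end{equation}

\begin{lemma}\label{l:heat}
The variable $X_t$ has a density $k_t$, and the following hold for every $r>0$.
\begin{enumerate}
\item[(i)] If $t=1/h(r)$, then $k_t\le Cr^{-n}$.
\item[(ii)] There is $t\le C/h(r)$ such that $k_t\ge c\pi_r$.
\item[(iii)] If $\varphi\in H_0(B_r)$, then $\int\varphi^2\le CV(r)^2\E(\varphi)$.
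\end{enumerate}
\end{lemma}

\begin{proof}
The symbol $\psi(\xi)=\int(1-\cos\xi\cdot y)K(y)\,dy$ is comparable to $h(1/|\xi|)$. Indeed, $j(|y|)$ is a superposition of characteristic functions of centered balls, and on each such ball the integrals of $1-\cos\xi\cdot y$ and of $\min\{1,|\xi|^2|y|^2\}$ are comparable.

If $t=1/h(\rho)$, it follows that $t\psi(\xi)\le C$ for $\rho|\xi|\le1$, and that $t\psi(\xi)\ge c(\rho|\xi|)^\beta$ for $\rho|\xi|\ge1$. Fourier inversion of $e^{-t\psi}$ gives
\[
k_t\le C\rho^{-n},\qquad k_t(0)\ge c\rho^{-n},\qquad|\nabla k_t|\le C\rho^{-n-1}.
\]
This proves (i), and shows that $k_t\ge c\rho^{-n}$ in $B_{c_1\rho}$ for a universal $c_1\in(0,1)$.

For (ii), write $K=K_1+K_2$ with $K_2=\frac12K\chi_{\{|y|\ge r\}}$. The kernel $K_1$ satisfies \eqref{K} with constant $2\Lambda$. So its heat kernel satisfies $k^{(1)}_t\ge cr^{-n}\chi_{B_r}$ at a time $t$ comparable to $1/h(r)$. The kernel $K_2$ generates a compound Poisson process, and $t\|K_2\|_{L^1}\le C$. Therefore
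\[
k_t\ge e^{-t\|K_2\|_{L^1}}\big(k^{(1)}_t+t\,k^{(1)}_t*K_2\big).
\]
For $|y|\ge r$ we have $k^{(1)}_t*K_2(y)\ge cj(2|y|)\ge cj(|y|)$, which proves (ii).

For (iii), the bound $|\hat\varphi|^2\le Cr^n\int\varphi^2$ shows that the frequencies $|\xi|\le c/r$ carry at most half of $\int|\hat\varphi|^2$. On the remaining frequencies, $\psi\ge ch(r)$.
\end{proof}

We localize by subtracting a cutoff function. Multiplying by one would require bounds on the increments of $v$.

\begin{lemma}\label{l:trunc}
Let $v\ge0$ satisfy $Lv\le-f$ in $B_r$, where $f\ge0$ is bounded. Suppose that $v\le M$ in $B_r$ and $T_r(v)\le M$. Then there is a function $w$ such that $0\le w\le v\chi_{B_{3r/4}}$, $w=v$ in $B_{r/2}$, and
\begin{equation}\label{trunc1}
Lw\le\big(CMh(r)-f\big)\chi_{\{w>0\}}\qquad\text{in }\R^n .
\end{equation}
If $v$ is admissible in $B_r$, then $w\in H_0(B_r)$ and
\begin{equation}\label{trunc2}
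\E(w)-2\E(v,w)\le CM^2h(r)r^n .
\end{equation}
\end{lemma}

We call $w$ the \emph{truncation} of $v$ in $B_r$.

\begin{proof}
Choose a smooth $0\le\phi\le2$ with $\phi=0$ in $B_{r/2}$, $\phi=2$ outside $B_{3r/4}$, and $|D^2\phi|\le Cr^{-2}$. Set
\[
g=v\chi_{B_r}-M\phi,\qquad w=g^+ .
\]
Since $K$ is even, $|L\phi|\le Ch(r)$. In $B_{7r/8}$ we also have
\[
|L(v\chi_{B_r^c})|\le C\int_{B_r^c}v(y)j(|y|)\,dy\le CMh(r).
\]
Thus $|L(v-g)|\le CMh(r)$ and $Lg\le F:=CMh(r)-f$ in $B_{7r/8}$.

For smooth, convex, nondecreasing $\Psi$, the mollifications of $g$ satisfy $L\Psi(g_\epsilon)\le\Psi'(g_\epsilon)F_\epsilon$. Letting $\epsilon\to0$ and then $\Psi(t)\to t^+$, we obtain Kato's inequality $Lw\le F\chi_{\{g>0\}}$ in $B_{7r/8}$. Outside $\overline{B_{3r/4}}$ we have $w=0$, and hence $Lw\le0$. This proves \eqref{trunc1}.

Finally, $\E(g,g^+)\ge\E(g^+)$, so $\E(v,w)\ge\E(w)-CMh(r)\int w$. This gives \eqref{trunc2}.
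\end{proof}

\begin{lemma}\label{l:max}
If $v\ge0$ and $Lv\le0$ in $B_r$, then $v\le CT_r(v)$ a.e.\ in $B_{r/2}$.
\end{lemma}

\begin{proof}
By mollification and \eqref{compare}, it suffices to treat a smooth subsolution $v$ in $B_{r'}$, $r'=3r/4$. Let $y$ maximize $v(y)(r'-|y|)^\gamma$ in $B_{r'}$, and put $\rho=(r'-|y|)/2$. Then $v\le2^\gamma v(y)$ in $B_\rho(y)$.

Let $w$ be the truncation of $v$ in $B_\rho(y)$, with $M=2^\gamma v(y)+T(v;y,\rho)$; it is continuous. We apply \eqref{dynkin} with $t=1/h(\theta\rho)$. By \eqref{trunc1}, \eqref{K} and Lemma \ref{l:heat}(i),
\[
v(y)=w(y)\le C\theta^{-n}T(v;y,\rho)+C\theta^\beta\big(v(y)+T(v;y,\rho)\big).
\]
For a small universal $\theta$, this and \eqref{compare} give $v(y)\le CT(v;y,\rho)\le C(r/\rho)^\gamma T_r(v)$. The conclusion follows from the choice of $y$.
\end{proof}

Lemma \ref{l:heat}(ii) lets us restate \eqref{product} as follows. If $w_1,w_2\ge0$ are bounded, $w_1w_2=0$, and $Lw_i+h(R)w_i\le Mh(R)$ in $\R^n$, then
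\begin{equation}\label{global}
T_r(w_1)\,T_r(w_2)\le CM^2\frac{h(R)}{h(r)}\qquad\text{for all }r>0 .
\end{equation}

\begin{theorem}\label{t:ACF}
Let $v_1,v_2\ge0$ satisfy $v_1v_2=0$ in $\R^n$ and $Lv_i\le0$ in $B_R$. Then
\[
h(r)\,T_r(v_1)\,T_r(v_2)\le C\,h(R)\,T_R(v_1)\,T_R(v_2)\qquad\text{for all }0<r\le R .
\]
\end{theorem}

\begin{proof}
We may assume $T_R(v_1)=T_R(v_2)=1$ and, by \eqref{compare}, that $r\le R/4$. By Lemma \ref{l:max}, the truncation $w_i$ of $v_i$ in $B_{R/2}$ satisfies $w_i\le C$ and $Lw_i\le Ch(R)$. So \eqref{global} holds with $M=C$. Since $w_i=v_i$ in $B_{R/4}$,
\[
T_r(v_i)\le T_r(w_i)+\frac1{h(r)}\int_{B_{R/4}^c}v_i(y)j(|y|)\,dy\le T_r(w_i)+C\frac{h(R)}{h(r)} .
\]
We multiply these two inequalities and use $T_r(w_i)\le C$ and $h(R)\le h(r)$.
\end{proof}

\section{Optimal regularity}\label{S:reg}

In this section $K$ has order $2s$, and constants may depend on $s$. We use the following interior estimate \cite[Section 2.4]{FR}: if $\mu<\min\{1,2s\}$ and $v$ is bounded in $\R^n$, then
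\begin{equation}\label{interior}
\|v\|_{C^{0,\mu}(B_{1/2})}\le C\big(\|v\|_{L^\infty(\R^n)}+\|Lv\|_{L^\infty(B_1)}\big).
\end{equation}
The \emph{harmonic replacement} of $u$ in a ball $B$ is $u+\varphi$, where $\varphi$ minimizes $\E(\varphi)+2\E(u,\varphi)$ over $H_0(B)$. It satisfies $L(u+\varphi)=0$ in $B$, and the minimum value is $-\E(\varphi)$.

\begin{lemma}\label{l:camp}
Let $u$ be admissible in $B_2$, with $T_2(u)\le A$. Suppose that for all $x\in B_{3/2}$ and $r\le1/4$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $T(u;x,r)\le Ar^s$;
\item[(b)] the harmonic replacement $u+\varphi$ of $u$ in $B_{r/4}(x)$ satisfies $\E(\varphi)\le A^2r^n$.
\end{enumerate}
Then $\|u\|_{C^{0,s}(B_{3/2})}\le CA$.
\end{lemma}

\begin{proof}
Fix $x$ and $s<\mu<\min\{1,2s\}$, and let $O(v,r)=\inf_{c\in\R}T(v-c;x,r)$. Suppose that $LH=0$ in $B_{r/4}(x)$. Then $|H-c|$ is a subsolution there, so Lemma \ref{l:max} bounds it in $B_{r/8}(x)$. Applying \eqref{interior}, rescaled, to $(H-c)\chi_{B_{r/8}(x)}$, we find
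\[
O(H,\theta r)\le C\theta^\mu O(H,r)\qquad\text{for }\theta\le1/64 .
\]
In case (b), Lemma \ref{l:heat}(iii) gives $\int|\varphi|\le CAr^{n+s}$. Taking $H=u+\varphi$, we obtain
\[
O(u,\theta r)\le C\theta^\mu O(u,r)+C_\theta Ar^s .
\]
In case (a) the same inequality follows from \eqref{compare}. Choose $\theta$ with $C\theta^\mu\le\theta^s/2$ and iterate. This gives $O(u,r)\le CAr^s$ for all $r\le1/4$, and Campanato's criterion completes the proof.
\end{proof}

\begin{theorem}\label{t:reg}
If $u$ is an almost minimizer in $B_2$, then $\|u\|_{C^{0,s}(B_{3/2})}\le C\big(T_2(u)+1+\omega(1)^{1/2}\big)$.
\end{theorem}

\begin{proof}
Testing \eqref{almost} with the harmonic replacement in $B_{r/4}(x)$ gives $\E(\varphi)\le C(1+\omega(1))r^n$. So alternative (b) of Lemma \ref{l:camp} always holds.
\end{proof}

In the next problem no volume term controls the cost of a replacement, and Theorem \ref{t:ACF} takes over that role. A \emph{segregated minimizer} in $D$ is a family $u_1,\dots,u_m\ge0$ of admissible functions, with $u_iu_l=0$ for $i\ne l$, such that
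\[
\sum_i\big(\E(\varphi_i)+2\E(u_i,\varphi_i)\big)\ge0
\]
whenever $B\Subset D$, $\varphi_i\in H_0(B)$, and the functions $u_i+\varphi_i$ satisfy the same constraints.

We will use the following observation here and in Section \ref{S:nondeg}. Let $v\ge0$ be admissible, let $0\le\eta\in C_c^\infty(B)$, and set $\zeta=\min\{v,\epsilon\eta\}$. Then $v-\zeta=(v-\epsilon\eta)^+$, and taking positive parts does not increase increments. Hence
\begin{equation}\label{markov}
\E(\zeta)-2\E(v,\zeta)\le\epsilon^2\E(\eta)-2\epsilon\,\E(v,\eta).
\end{equation}

\begin{theorem}\label{t:seg}
Let $u_1,\dots,u_m$ be a segregated minimizer in $B_2$, with $T_2(u_i)\le A$ for all $i$. Then $\|u_i\|_{C^{0,s}(B_{3/2})}\le CA$, where $C=C(n,s,\Lambda,m)$.
\end{theorem}

\begin{proof}
By \eqref{markov} and minimality, $Lu_i\le0$ in $B_2$ for all $i$. Fix $i$, $x\in B_{3/2}$ and $r\le1/4$, and suppose that $T(u_i;x,r)>Ar^s$. Theorem \ref{t:ACF} then gives $T(u_l;x,r)\le CAr^s$ for all $l\ne i$.

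Let $w_l$ be the truncation of $u_l$ in $B_{r/2}(x)$. The function $u_l-w_l$ is nonnegative and vanishes in $B_{r/4}(x)$. By Lemma \ref{l:max} and \eqref{trunc2}, passing from $u_l$ to $u_l-w_l$ raises the energy by at most $CA^2r^n$. We may now replace $u_i$ by its harmonic replacement $u_i+\varphi$ in $B_{r/4}(x)$, which is nonnegative by the maximum principle. Minimality gives $\E(\varphi)\le CA^2r^n$, so Lemma \ref{l:camp} applies to $u_i$.
\end{proof}

\section{Nondegeneracy}\label{S:nondeg}

We return to the general assumptions \eqref{K}. For $v\ge0$, define the interaction term
\[
I[v](x)=\int v(y)K(y-x)\,dy\in[0,\infty].
\]
The first lemma shows that each phase of an almost minimizer is close to a subsolution, and that the opposite phase makes this subsolution strict. Both lemmas of this section also hold with $u^+$ and $u^-$ interchanged.

\begin{lemma}\label{l:replace}
Let $u$ be an almost minimizer in $D$, and let $B_r\Subset D$. There is an admissible $v$ with $0\le v\le u^+$ and $u^+-v\in H_0(B_r)$ such that
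\begin{equation}\label{strict}
Lv\le-I[u^-]\chi_{\{v>0\}}\quad\text{in }B_r,\qquad\int(u^+-v)\le C\omega(r)^{1/2}r^nV(r).
\end{equation}
Moreover, if $w\in H_0(B_r)$, $0\le w\le v$, and $w=v$ in a set $E\subset B_r$, then
\begin{equation}\label{volume}
\lambda^+|\{u>0\}\cap E|\le\E(w)-2\E(v,w)+\omega(r)r^n .
\end{equation}
\end{lemma}

\begin{proof}
Consider $F(\varphi)=\E(\varphi)-2\E(u,\varphi)$ on the closed convex set $\{\varphi\in H_0(B_r):0\le\varphi\le u^+\}$. Testing \eqref{almost} with $-\varphi$ gives
\begin{equation}\label{Flower}
F(\varphi)\ge\lambda^+|\{0<u=\varphi\}|-\omega(r)r^n .
\end{equation}
Let $\varphi_0$ minimize $F$ on this set, and put $v=u^+-\varphi_0$. The function $t\mapsto F(t\varphi_0)$ attains its minimum over $[0,1]$ at $t=1$, which implies $F(\varphi_0)\le-\E(\varphi_0)$. By \eqref{Flower}, $\E(\varphi_0)\le\omega(r)r^n$. Lemma \ref{l:heat}(iii) now gives the integral bound in \eqref{strict}.

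Let $w\in H_0(B_r)$ with $0\le w\le v$. Since $wu^-=0$, we have $\E(u^-,w)=-\int wI[u^-]$. Therefore
\begin{equation}\label{Fdiff}
0\le F(\varphi_0+w)-F(\varphi_0)=\E(w)-2\E(v,w)-2\int wI[u^-].
\end{equation}
Take $w=\min\{v,\epsilon\eta\}$ with $0\le\eta\in C_c^\infty(B_r)$, use \eqref{markov}, and divide by $2\epsilon$. As $\epsilon\downarrow0$, monotone convergence gives
\[
\E(v,\eta)+\int_{\{v>0\}}\eta\,I[u^-]\le0,
\]
which is the differential inequality in \eqref{strict}.

If $w=v$ in $E$, then $\varphi_0+w=u^+$ in $E$. So \eqref{volume} follows from \eqref{Flower}, \eqref{Fdiff} and $F(\varphi_0)\le0$.
\end{proof}

\begin{lemma}\label{l:nondeg}
There is a universal $\epsilon>0$ with the following property. Let $u$ be an almost minimizer in $D$, let $x$ be a point of density one for $\{u>0\}$, and suppose that $B_r(x)\Subset D$ and $\omega(r)\le\epsilon^6$. Then $T(u^+;x,r)\ge\epsilon V(r)$.
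\end{lemma}

\begin{proof}
Take $x=0$, and suppose that $T_r(u^+)\le\epsilon V(r)$. Let $v$ be given by Lemma \ref{l:replace}. By Lemma \ref{l:max}, $v\le C\epsilon V(r)$ in $B_{r/2}$. Apply \eqref{volume} to the truncation of $v$ in $B_{r/2}$. By \eqref{trunc2},
\begin{equation}\label{density}
|\{u>0\}\cap B_{r/4}|\le C\epsilon^2r^n .
\end{equation}
Together with \eqref{strict} and the bound on $v$, this gives $\int_{B_{r/4}}u^+\le C\epsilon^3r^nV(r)$. For $\theta\le1/4$ we then have, using \eqref{basic},
\[
T_{\theta r}(u^+)\le C\theta^{-n}\epsilon^3V(r)+C\frac{h(r)}{h(\theta r)}\epsilon V(r)
\le\big(C\theta^{-n-1}\epsilon^2+C\theta^{\beta/2}\big)\,\epsilon V(\theta r).
\]
Choose first $\theta$ and then $\epsilon$ small, so that $T_{\theta r}(u^+)\le\epsilon V(\theta r)$. By induction, \eqref{density} holds at all the scales $\theta^kr$. For small $\epsilon$, this contradicts the assumption that the origin has density one.
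\end{proof}

\section{Separation of the free boundaries}\label{S:sep}

Two nondegenerate phases exactly saturate Theorem \ref{t:ACF}. We now show that their interaction improves that inequality by a small factor at each scale. These factors accumulate without bound, and the accumulation is measured by the decay of $r^2h(r)$.

\begin{proposition}\label{p:gain}
Let $0<r\le R$, and let $v_\pm\ge0$ satisfy $v_+v_-=0$ in $\R^n$ and
\[
Lv_-\le0,\qquad Lv_+\le-I[v_-]\chi_{\{v_+>0\}}\qquad\text{in }B_R .
\]
Suppose that $T_R(v_\pm)\le AV(R)$, and that $T_\rho(v_\pm)\ge aV(\rho)$ for all $r\le\rho\le R$. Then
\[
r^2h(r)\ge c\,R^2h(R),\qquad c=c(n,\Lambda,\beta,a,A)>0 .
\]
\end{proposition}

\begin{proof}
In this proof constants may also depend on $a$ and $A$. We write $j$ and $V$ for $j(|y|)$ and $V(|y|)$ inside integrals over $\R^n$.

\textit{Step 1: both phases have size $V$ at every scale.}
Theorem \ref{t:ACF} gives $T_\rho(v_+)T_\rho(v_-)\le CV(\rho)^2$. By the assumed lower bounds and Lemma \ref{l:max},
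\begin{equation}\label{upper}
T_\rho(v_\pm)\le CV(\rho),\qquad v_\pm\le CV(\rho)\ \text{ in }B_{\rho/2},\qquad\text{for }r\le\rho\le R .
\end{equation}
For $N\ge1$ and $Nr\le\rho\le R$, we have
\[
aV(\rho/N)\le T_{\rho/N}(v_\pm)\le C(\rho/N)^{-n}\int_{B_\rho}v_\pm+\frac{h(\rho)}{h(\rho/N)}T_\rho(v_\pm).
\]
By \eqref{upper} and \eqref{basic}, the last term is at most $CN^{-\beta/2}V(\rho/N)$. We fix $N$ so large that it can be absorbed, and obtain $\int_{B_\rho}v_\pm\ge c\rho^nV(\rho)$. By \eqref{upper}, a small concentric ball contributes at most half of this lower bound. So there is $\kappa\in(0,1/2)$ such that
\begin{equation}\label{lower}
\int_{B_\rho\setminus B_{\kappa\rho}}v_\pm\ge c\rho^nV(\rho)\qquad\text{for }Nr\le\rho\le R .
\end{equation}

\textit{Step 2: a larger subsolution supported in the positive phase.}
We may assume $R\ge16Nr$, since otherwise the claim follows from $h(r)\ge h(R)$. Let $\rho_k=2^{-k}R$, and let $m$ be the largest integer with $\rho_{m+2}\ge Nr$. For $1\le k\le m$, set
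\[
b_k=V(\rho_k)\int_{B_{\rho_k}\setminus B_{\rho_{k+1}}}v_-\,j .
\]
By \eqref{upper}, $b_k\le C$. If $|x|<\rho_{k+1}\le|y|$, then $K(y-x)\ge cj(|y|)$. Hence, for some $c_1>0$,
\[
I[v_-]\ge f:=c_1\sum_{k=1}^m\frac{b_k}{V(\rho_k)}\chi_{B_{\rho_{k+1}}} .
\]
For $0\le k\le m$, let $w_k$ be the truncation of $v_+$ in $B_{\rho_{k+1}}$. Then $w_k=v_+$ in $B_{\rho_{k+2}}$ and $w_k\le CV(\rho_k)\chi_{B_{\rho_{k+1}}}$. Since $hV=1/V$ and $\{w_k>0\}\subset\{v_+>0\}$, \eqref{trunc1} gives
\begin{equation}\label{wk}
Lw_k\le\Big(\frac{C_1}{V(\rho_k)}-f\Big)\chi_{\{w_k>0\}}\qquad\text{in }\R^n .
\end{equation}
For a small $\delta>0$, define $\theta_0=1$, $\theta_k=(1+\delta b_k)\theta_{k-1}$, and
\[
W=w_0+\sum_{k=1}^m(\theta_k-\theta_{k-1})w_k .
\]

We claim that $LW\le C_1/V(R)$ if $\delta\le c_1/C_1$. We add the inequalities \eqref{wk} with these coefficients and evaluate the resulting right-hand side at a point $x$. The claimed bound is clear if $w_k(x)=0$ for all $k\geq1$. Otherwise, let $l\ge1$ be the largest index with $w_l(x)>0$. Then $x\in B_{\rho_{l+1}}$, and $w_k(x)=v_+(x)>0$ for every $k\le l-1$. The coefficients of $w_0,\dots,w_{l-1}$ add up to $\theta_{l-1}$. So the right-hand side is at most
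\[
\frac{C_1}{V(R)}+C_1\delta\sum_{k=1}^l\frac{\theta_{k-1}b_k}{V(\rho_k)}-\theta_{l-1}\,c_1\sum_{k=1}^l\frac{b_k}{V(\rho_k)}\le\frac{C_1}{V(R)},
\]
which proves the claim. After decreasing $\delta$, we also have
\[
W\le C\sum_{k\geq0}(1+C\delta)^k2^{-k\beta/2}V(R)\le CV(R).
\]

\textit{Step 3: the total interaction is bounded.}
Let $w_-$ be the truncation of $v_-$ in $B_{R/2}$. The pair $W,w_-$ satisfies the hypotheses of \eqref{global} with $M=CV(R)$. Therefore $T_\rho(W)T_\rho(w_-)\le CV(\rho)^2$ for all $\rho$.

Take $\rho=\rho_{m+2}$. In $B_\rho$ we have $W=\theta_mv_+$ and $w_-=v_-$, so \eqref{lower} yields $\theta_m\le C$. Since $\theta_m\ge\delta\sum_kb_k$, we conclude that
\begin{equation}\label{total}
\int_{B_{R/2}\setminus B_{\rho_{m+1}}}v_-\,V\,j\le\sum_{k=1}^mb_k\le C .
\end{equation}
On the other hand, \eqref{lower} gives, for $Nr\le\rho\le R$,
\[
\int_{B_\rho\setminus B_{\kappa\rho}}v_-\,V\,j\ge c\,\frac{\rho^nj(\rho)}{h(\rho)} .
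\]
We integrate this against $d\rho/\rho$ over $\rho_{m+1}/\kappa\le\rho\le R/2$ and use \eqref{total}. The rest of the interval $[r,R]$ has bounded logarithmic length, and $\rho^nj(\rho)\le Ch(\rho)$. Thus
\begin{equation}\label{dini}
\int_r^R\frac{\rho^{n-1}j(\rho)}{h(\rho)}\,d\rho\le C .
\end{equation}

\textit{Step 4: conclusion.}
We have $(\rho^2h(\rho))'=2\rho\int_{|y|>\rho}j$, and \eqref{K} gives $\int_0^\sigma\frac{d\rho}{\rho h(\rho)}\le C/h(\sigma)$. By Fubini's theorem,
\[
\log\frac{R^2h(R)}{r^2h(r)}
=2\int_{|y|>r}j(|y|)\int_r^{\min\{|y|,R\}}\frac{d\rho}{\rho h(\rho)}\,dy
\le C\int_r^R\frac{\rho^{n-1}j(\rho)}{h(\rho)}\,d\rho+\frac{C}{h(R)}\int_{|y|>R}j .
\]
The first term is bounded by \eqref{dini}, and the second by the definition of $h$.
\end{proof}

\begin{lemma}\label{l:gap}
There is a universal $c_0>0$ with the following property. Let $u$ be an almost minimizer in $D$, and let $x_\pm$ be points of density one for $\{\pm u>0\}$. Suppose that $B_R(x_+)\Subset D$, $r>0$, and
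\[
2|x_+-x_-|\le r\le R,\qquad T(u;x_+,R)\le AV(R),\qquad\omega(R)\le c_0(r/R)^{2n+2}.
\]
Then $r^2h(r)\ge c\,R^2h(R)$, where $c=c(n,\Lambda,\beta,\lambda^\pm,A)>0$.
\end{lemma}

\begin{proof}
Take $x_+=0$, and let $r\le\rho\le R$. Then $B_{\rho/2}(x_\pm)\subset B_\rho$. So Lemma \ref{l:nondeg} and \eqref{compare} give $T_\rho(u^\pm)\ge2aV(\rho)$ for a universal $a>0$.

Let $v_\pm\le u^\pm$ be the functions given by Lemma \ref{l:replace} in $B_R$. By \eqref{strict} and \eqref{basic},
\[
T_\rho(u^\pm-v_\pm)\le C(R/r)^{n+1}\omega(R)^{1/2}V(\rho)\le aV(\rho)
\]
if $c_0$ is small. Since $I[u^-]\ge I[v_-]$, Proposition \ref{p:gain} applies to $v_\pm$.
\end{proof}

\begin{theorem}\label{t:sep}
Assume \eqref{K}, and let $u$ be a minimizer in $B_2$ with $T_2(u)\le AV(1)$. If $x_\pm\in B_1\cap\spt u^\pm$, then $d=|x_+-x_-|$ is positive and $d^2h(d)\ge c\,h(1)$, where $c=c(n,\Lambda,\beta,\lambda^\pm,A)>0$.
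\end{theorem}

\begin{proof}
Suppose first that $x_\pm$ are points of density one for $\{\pm u>0\}$. If $d\le1/4$, apply Lemma \ref{l:gap} with $R=1/2$ and $r=2d$. If $d>1/4$, the bound follows from the monotonicity of $r^2h(r)$.

Points of density one are dense in $\spt u^\pm$. The function $r^2h(r)=\int\min\{r^2,|y|^2\}j(|y|)\,dy$ is continuous and tends to zero as $r\to0$, by dominated convergence. The general case follows.
\end{proof}

\begin{theorem}\label{t:sep2}
Let $K$ have order $2s$, and let $u$ be an almost minimizer in $B_2$ with gauge $\omega$ and $T_2(u)\le A$. Then
\[
\operatorname{dist}\big(\{u>0\}\cap B_1,\{u<0\}\cap B_1\big)\ge d_0,\qquad d_0=d_0(n,s,\Lambda,\lambda^\pm,\omega,A)>0 .
\]
\end{theorem}

\begin{proof}
By Theorem \ref{t:reg}, $u\in C^{0,s}(B_{3/2})$. Let $x_\pm\in B_1$ satisfy $\pm u(x_\pm)>0$, and put $d=|x_+-x_-|$. Since $u$ vanishes somewhere on the segment joining these points, Theorem \ref{t:reg} gives
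\[
T(u;x_+,R)\le A_1V(R)\qquad\text{for }d\le R\le1/4,
\]
where $A_1$ depends only on the listed quantities.

Let $c$ be the constant of Lemma \ref{l:gap} for $A_1$. Choose $\theta\in(0,1)$ with $\theta^{2-2s}<c$, and then $R\le1/4$ with $\omega(R)\le c_0\theta^{2n+2}$. If $2d\le\theta R$, then Lemma \ref{l:gap} with $r=\theta R$ gives $\theta^{2-2s}\ge c$, a contradiction. So we may take $d_0=\theta R/2$.
\end{proof}

Finally, we show that any amount of local diffusion allows the phases to touch.

\begin{proposition}\label{p:touch}
Assume that $\int_{|y|>1}|y|K(y)\,dy<\infty$ and $\lambda^+=\lambda^-=\lambda$. Let $\epsilon>0$, and replace $\E(u)$ by $\E(u)+\epsilon\int|\nabla u|^2$. If $\epsilon M^2\ge\lambda$, then $u=Mx_n$ is a minimizer in $\R^n$.
\end{proposition}

\begin{proof}
We have $Lu=\Delta u=0$. So a compactly supported perturbation $\varphi\in H^1(\R^n)$ changes the energy by
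\[
\E(\varphi)+\epsilon\int|\nabla\varphi|^2-\lambda|\{u+\varphi=0\}| .
\]
This is nonnegative, because $\nabla\varphi=-Me_n$ a.e.\ on $\{u+\varphi=0\}$.
\end{proof}

\section{Future directions}

Theorem \ref{t:FH} holds for all L\'evy operators, whereas our separation theorem requires $K$ to be comparable to a radial function. It would be interesting to treat singular kernels, such as that of $\sum_i(-\partial_i^2)^s$, for which a point of one phase need not interact with the other phase at all. We also leave open whether the flatness theorem of \cite{AS} extends to almost minimizers for general kernels; for one-phase minimizers, see \cite{RW2}. Finally, half-spaces give equality in Lemma \ref{l:walk}. A stability theorem for that lemma could serve as a substitute for the Weiss formula in the analysis of blow-ups.

\end{document}
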